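\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fct}[thm]{Fact}
\newtheorem{qu}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bN}{\mathbf N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\Eone}{\mathbb E_1}
\newcommand{\restr}{\mathord{\upharpoonright}}
\newcommand{\lz}{\leavevmode\unskip\penalty9999\hbox{}\nobreak\hfill\quad\hbox{$\lozenge$}}

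\begin{document}

\title{A dichotomy for analytic subgroups of Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an analytic subgroup of a Polish group is Polishable if and only if $\Eone$ does not embed into its coset equivalence relation. Solecki had proved this for abelian Borel subgroups and for increasing unions of Polishable subgroups. We make no algebraic assumption, and we obtain Borelness as a part of the conclusion.

As an application, we get corresponding dichotomies for analytic equivalence relations invariant under transitive actions and for analytic strong types in NIP theories.
\end{abstract}

\maketitle

\section{Introduction}

Given a subgroup $H$ of a Polish group $G$, write $E_H$ for the relation on $G$ of lying in the same right coset of $H$. Up to Borel bireducibility, all equivalence relations invariant under continuous transitive actions of Polish groups have this form, as do many strong types in model theory. It is natural to ask how much the complexity of $E_H$ says about $H$ as a topological group. For the simplest equivalence relations, the answer is classical.

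\begin{fct}[\cite{Mil77}]
\label{fct:miller}
The relation $E_H$ is smooth if and only if $H$ is closed.\lz
\end{fct}

In \cite{Rz18}, Rzepecki carried results of this kind over to non-transitive actions, in both a topological and a model-theoretic setting.

We are concerned with a higher dividing line, namely reducibility to orbit equivalence relations of Polish group actions. Here the known obstruction is $\Eone$, the relation of eventual equality of sequences of reals.

\begin{fct}[{\cite[Section 4]{KL97}}]
\label{fct:KL}
The relation $\Eone$ is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group.\lz
\end{fct}

Kechris and Louveau asked whether $\Eone$ is the only obstruction. For coset relations, the problem has a sharper form. If $H$ is \emph{Polishable}, that is, if it has a Polish group topology finer than the one inherited from $G$, then $E_H$ is an orbit equivalence relation. \emph{If a Borel subgroup $H$ is not Polishable, does $\Eone$ reduce to $E_H$?} Solecki gave a positive answer for ideals of subsets of $\bN$, even analytic ones, in \cite{Sol99a}. He later proved the following, which is the strongest published result that we know of (see also the introduction of \cite{Lup26}).

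\begin{fct}[\cite{Sol09}]
\label{fct:solecki}
Let $H$ be a Borel subgroup of a Polish group. Assume that $H$ is abelian, or that it is the union of an increasing sequence of Polishable subgroups. Then either $H$ is Polishable, or $\Eone$ embeds continuously into $E_H$.\lz
\end{fct}

The goal of this paper is to solve the problem for all Borel subgroups, and in fact for all analytic ones.

\begin{mainthm}[Short form of Corollary~\ref{cor:main}]
Let $H$ be an analytic subgroup of a Polish group $G$. Then exactly one of the following holds:
\begin{enumerate}
\item $H$ is Polishable (and hence Borel),
\item $\Eone$ embeds continuously into $E_H$.\lz
\end{enumerate}
\end{mainthm}

The first difficulty is conjugation, and our way of handling it resembles the weak orbitality of \cite{Rz18}. There, an invariant relation which does not come from a normal subgroup is described using conjugates of a subgroup, with the conjugating elements restricted by a \emph{witness set}. Control over that set is what turns information about single classes into a uniform statement. In Section~\ref{sec:large}, we attach a witness set to a notion of largeness for closed subsets of $G$. We call a closed set $F$ \emph{weakly syndetic} if its largeness is witnessed by $FF^{-1}$. In Section~\ref{sec:embed}, we show that in the absence of $\Eone$, every countable closed cover of $H$ has a weakly syndetic member. A second embedding of $\Eone$, built from the outcome of the first, then eliminates the witness (Theorem~\ref{thm:cover}).

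In Section~\ref{sec:polish}, we use this to construct a decreasing sequence of $\omega_1$ Polish groups containing $H$. The second difficulty is to show that the sequence reaches $H$, since an analytic group has no Borel rank to induct on. We do this with a reflection argument (Lemma~\ref{lem:reflection}). Section~\ref{sec:inv} contains the applications to invariant equivalence relations.

Several ingredients come from earlier work. The plan of extracting a group topology from closed sets when $\Eone$ is absent is Solecki's \cite{Sol99a,Sol09}. Lemma~\ref{lem:prune} is an easy form of his covering theorem from \cite{Sol94}. For a subgroup already known to be Polishable, our sequence of groups is the canonical approximation of \cite{Sol99b} and \cite{FS06}, which for vector spaces goes back to \cite{SR76}. The bookkeeping in the embeddings of $\Eone$ is of the kind used in \cite{KL97}, and the reflection argument was suggested by the bound on Scott ranks in \cite{Nad74}. The proof does not use Fact~\ref{fct:solecki}.

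\section{Preliminaries}
\label{sec:prelims}

\subsection{Descriptive set theory}
We refer to \cite{Kec95} for the basic facts about analytic sets and Baire category. We write $\cN$ for the Baire space $\bN^{\bN}$, and $s0$, $s1$ for the two immediate extensions of a finite binary sequence $s$.

\begin{dfn}
Let $E$ and $F$ be equivalence relations on $X$ and $Y$. A \emph{reduction} of $E$ to $F$ is a map $f\colon X\to Y$ such that $x\mathrel E x'\iff f(x)\mathrel F f(x')$. We write $E\leq_B F$ if there is a Borel reduction, and $E\sqsubseteq_c F$ if there is a continuous injective one, that is, a \emph{continuous embedding}. We write $E\sim_B F$ if $E\leq_B F\leq_B E$. A relation is \emph{smooth} if it is Borel reducible to equality of reals.\lz
\end{dfn}

It will be convenient to place $\Eone$ on the Cantor set. Fix a function $\nu\colon\bN\to\bN$ which takes every value infinitely often and satisfies $\nu(j)\leq j$. The fibres of $\nu$ identify $2^{\bN}$ with $(2^{\bN})^{\bN}$.

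\begin{dfn}
\label{dfn:E1}
For binary sequences $s,t$ of the same finite or infinite length, put $s\equiv_n t$ if $s(i)=t(i)$ for all $i$ with $\nu(i)\geq n$. The relation $\Eone$ on $2^{\bN}$ is the union of the increasing sequence of relations $\equiv_n$.\lz
\end{dfn}

Note that all elements of $2^j$ are $\equiv_j$-equivalent.

\subsection{Polish groups}
The neutral element is denoted by $e$. For $H\leq G$, we have $x\mathrel{E_H}y$ if and only if $xy^{-1}\in H$. Polishable subgroups are Borel, by the Lusin--Souslin theorem \cite[15.1]{Kec95}. We will use two more standard facts.

\begin{fct}[{Pettis; see \cite[9.9 and 21.6]{Kec95}}]
\label{fct:pettis}
A dense, non-meagre, analytic subgroup of a Polish group is the whole group.\lz
\end{fct}

\begin{fct}[{see \cite[Section 3.6]{AT08} and \cite[Sections 2.1, 2.2]{Gao09}}]
\label{fct:completion}
A separable, first countable, Hausdorff topological group $L$ is a dense subgroup of a Polish group $\hat L$, called its two-sided completion. Every continuous homomorphism from $L$ to a Polish group extends to a continuous homomorphism on $\hat L$.\lz
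\end{fct}

\section{Large sets and their witnesses}
\label{sec:large}

In this section and the next, $G$ is a Polish group and $H\leq G$ is an analytic subgroup. All notions defined here are relative to this pair.

\subsection{Probes}
The group $H$ has no notion of Baire category of its own, so we test it with maps from Polish spaces.

\begin{dfn}
A \emph{probe} is a continuous map $\sigma\colon P\to G$ with values in $H$, where $P$ is a nonempty Polish space. A \emph{piece} of $\sigma$ is a set $\sigma[U]$, where $U\subseteq P$ is nonempty and open. The \emph{product} $\sigma\otimes\tau$ of two probes is the probe $(p,q)\mapsto\sigma(p)\tau(q)$.\lz
\end{dfn}

The restriction of a probe to a nonempty open set is a probe, and so is the translate of a probe by an element of $H$. Every piece of $\sigma\otimes\tau$ contains a set $ST$, where $S$ is a piece of $\sigma$ and $T$ is a piece of $\tau$.

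\begin{lem}
\label{lem:prune}
Let $\cF$ be a family of closed subsets of $G$. Then $H$ is covered by countably many members of $\cF$ if and only if every probe has a piece contained in a member of $\cF$.
\end{lem}
\begin{proof}
The forward implication is the Baire category theorem. For the converse, call a set \emph{covered} if it lies in a countable union of members of $\cF$, and suppose that $H$ is not covered. Let $\pi\colon\cN\to H$ be a continuous surjection. Remove from $\cN$ all open sets with covered image, and let $P$ be the remaining closed set. By second countability, $\pi[\cN\setminus P]$ is covered, so $P\neq\emptyset$. If $U$ is open and $\pi[U\cap P]$ lies in a member of $\cF$, then $\pi[U]$ is covered, so $U\cap P=\emptyset$. Hence no piece of $\pi\restr_P$ lies in a member of $\cF$.
\end{proof}

\subsection{Syndetic and weakly syndetic sets}

\begin{dfn}
\label{dfn:large}
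Let $F\subseteq G$ be closed and let $W\subseteq G$. We say that $F$ is \emph{large with witness $W$} if every probe has a piece $S$ such that
\[
aSb\subseteq F\quad\text{for some }a\in W\cap H\text{ and }b\in H.
\]
We call $F$ \emph{syndetic} if it is large with witness $\{e\}$, and \emph{weakly syndetic} if it is large with witness $FF^{-1}$.\lz
\end{dfn}

Both properties pass to closed supersets.

\begin{prop}
\label{prop:syndetic}
Let $F\subseteq G$ be closed.
\begin{enumerate}
\item\label{it:synd_cover} $F$ is syndetic if and only if $H\subseteq F\Gamma$ for some countable $\Gamma\subseteq H$.
\item\label{it:synd_transl} If $F$ is syndetic and $a,b\in H$, then $aFb$ is syndetic.
\item\label{it:synd_weak} If $F$ is large with witness $W$, then $\overline{W^{-1}F}$ is syndetic. In particular, if $F$ is weakly syndetic, then $\overline{FF^{-1}F}$ is syndetic.
\end{enumerate}
\end{prop}
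\begin{proof}
For \eqref{it:synd_cover}, apply Lemma~\ref{lem:prune} to the family $\{Fb\mid b\in H\}$. For \eqref{it:synd_transl}, given a probe $\sigma$, apply the definition to the probe $a^{-1}\sigma$. For \eqref{it:synd_weak}, note that $aSb\subseteq F$ means $Sb\subseteq a^{-1}F$.
\end{proof}

When $H$ is abelian, every large set is syndetic, whatever the witness. In general, largeness with an unrestricted witness says little.

\begin{ex}
Let $G=\mathbf R^{\mathbf Z}\rtimes\langle t\rangle$, where $t$ is the shift. Let $F$ be the closed subgroup of sequences vanishing at all positive integers, and let $H=\langle F,t\rangle$. Then $H=\bigcup_{k,l\in\mathbf Z}t^kFt^l$, so $F$ is large with witness $H$. However, $FF^{-1}F=F$ has uncountable index in $H$, so $F$ is not weakly syndetic.\lz
\end{ex}

\subsection{Thick sets}
The following sets will be the neighbourhoods of $e$ in a new topology on $H$.

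\begin{dfn}
A closed set $C\subseteq G$ is \emph{thick} if every probe has a piece $S$ such that $SS^{-1}\subseteq C$.\lz
\end{dfn}

\begin{prop}
\label{prop:thick}\leavevmode
\begin{enumerate}
\item Every closed neighbourhood of $e$ is thick, and every thick set contains $e$.
\item The family of thick sets is closed under finite intersections, inversion and conjugation by elements of $H$.
\item Every thick set is syndetic. If $F$ is syndetic, then $\overline{FF^{-1}}$ is thick.
\end{enumerate}
\end{prop}
\begin{proof}
The first point follows from the continuity of probes, as pieces are nonempty. In the second, for intersections we restrict a probe twice. For inversion, note that $SS^{-1}$ is symmetric. To see that $hCh^{-1}$ is thick, apply the thickness of $C$ to probes of the form $h^{-1}\sigma$. For the third point, $SS^{-1}\subseteq C$ gives $Ss^{-1}\subseteq C$ for any $s\in S$, while $Sb\subseteq F$ gives $SS^{-1}\subseteq FF^{-1}$.
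\end{proof}

\section{Closed covers and embeddings of \texorpdfstring{$\Eone$}{E1}}
\label{sec:embed}

In this section, we show that if $\Eone$ does not embed into $E_H$, then every countable closed cover of $H$ has a member containing a translate of a thick set.

\subsection{Preparatory lemmas for the embeddings}
We need two ways of pushing an element of $H$ out of a closed set. The first is where the choice of the witness $FF^{-1}$ matters.

\begin{dfn}
A probe \emph{escapes} a closed set $F$ if $Sb\not\subseteq F$ for each of its pieces $S$ and each $b\in H$.\lz
\end{dfn}

If $\sigma$ escapes $F$, then so do its restrictions to nonempty open sets, and so does $\sigma\otimes\tau$ for any probe $\tau$.

\begin{lem}
\label{lem:escape}
Let $F$ be a closed set which is not weakly syndetic, and let $\sigma\colon P\to G$ be a probe. Then there are a nonempty open $U\subseteq P$ and a probe $\sigma'$ such that $(\sigma\restr_U)\otimes\sigma'$ escapes $F$.
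\end{lem}
\begin{proof}
If $\sigma$ escapes $F$, then any $U$ and $\sigma'$ will do. Otherwise, $\sigma[U]b\subseteq F$ for some nonempty open $U$ and some $b\in H$. Fix $c\in\sigma[U]$. For every $p\in U$ we have
\[
\sigma(p)c^{-1}=(\sigma(p)b)(cb)^{-1}\in FF^{-1}\cap H.
\]
Let $\tau$ be a probe showing that $F$ is not weakly syndetic, and put $\sigma'=c^{-1}\tau$. Each piece of $(\sigma\restr_U)\otimes\sigma'$ contains a set $\sigma(p)c^{-1}T$, where $p\in U$ and $T$ is a piece of $\tau$. By the choice of $\tau$, no right translate of this set by an element of $H$ is contained in $F$.
\end{proof}

The second way handles finitely many closed sets with a single pair of points.

\begin{dfn}
Let $\tau$ be a probe. A closed set is \emph{$\tau$-thin} if it contains no set of the form $aSS^{-1}b$, where $S$ is a piece of $\tau$ and $a,b\in H$.\lz
\end{dfn}

If $Z$ is $\tau$-thin, then so is $aZb$ for all $a,b\in H$.

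\begin{lem}
\label{lem:thin}
Suppose that $A\subseteq G$ has weakly syndetic closure and that $Z_1,\dots,Z_r$ are $\tau$-thin. Then $AA^{-1}\not\subseteq Z_1\cup\dots\cup Z_r$.
\end{lem}
\begin{proof}
We first show, by induction on $r$, that if $S_1,\dots,S_r$ are pieces of $\tau$, while $a,b\in H$ and $O$ is an open neighbourhood of $ab$, then
\begin{equation}
\label{eq:thin}
\tag{$*$}
aS_1\cdots S_rS_r^{-1}\cdots S_1^{-1}b\quad\text{meets}\quad O\setminus(Z_1\cup\dots\cup Z_r).
\end{equation}
For $r=0$, this says that $ab\in O$. For $r>0$, by continuity there is a piece $S\subseteq S_1$ with $aSS^{-1}b\subseteq O$. Since $Z_1$ is $\tau$-thin, there are $u,v\in S$ with $auv^{-1}b\notin Z_1$. Now apply the inductive hypothesis to $S_2,\dots,S_r$ and $Z_2,\dots,Z_r$, with the elements $au$, $v^{-1}b$ and the open set $O\setminus Z_1$.

Apply the weak syndeticity of $\overline A$ to the product of $r$ copies of $\tau$. We get pieces $S_i$ of $\tau$ and $c,d\in H$ with $cS_1\cdots S_rd\subseteq\overline A$. By \eqref{eq:thin} with $a=c$, $b=c^{-1}$ and $O=G$, the set $\overline A\,\overline A^{-1}$ is not contained in $Z_1\cup\dots\cup Z_r$. This union is closed, so it does not contain $AA^{-1}$ either.
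\end{proof}

\subsection{Results on closed covers}

\begin{prop}
\label{prop:embed}
Suppose that $H\subseteq\bigcup_{k\in\bN}F_k$, where the sets $F_k$ are closed, and that one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item no $F_k$ is weakly syndetic,
\item there are probes $\rho$ and $\tau$ such that every piece of $\rho$ has weakly syndetic closure and every $F_k$ is $\tau$-thin.
\end{enumerate}
Then $\Eone\sqsubseteq_c E_H$.
\end{prop}
\begin{proof}
After renumbering, we may assume that $e\in F_0$. We will choose probes $\sigma_n\colon P_n\to G$ one at a time. We write
\[
L_n(x)=\sigma_0(x_0)\sigma_1(x_1)\cdots\sigma_n(x_n),\qquad L_{-1}(x)=e,
\]
for any sufficiently long sequence $x$ with $x_i\in P_i$. Diameters refer to fixed complete metrics on $G$ and on the spaces $P_n$.

Suppose that finitely many probes have been chosen. A \emph{$j$-system} consists of nonempty open sets $B_n(s)\subseteq P_n$, for each chosen $\sigma_n$ and each $s\in 2^j$, such that $B_n(s)=B_n(t)$ whenever $s\equiv_n t$. We put $B(s)=\prod_nB_n(s)$. Thus a system amounts to one open subset of $P_n$ for each $n$ and each $\equiv_n$-class, and these finitely many sets can be shrunk independently of one another. Similarly, a \emph{$j$-array} consists of points $x_n(s)\in P_n$ such that $x_n(s)=x_n(t)$ whenever $s\equiv_n t$. Every system contains an array, and it can be shrunk to arbitrarily small neighbourhoods of the points of that array.

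\smallskip
\emph{The requirements.} For each $j$, we construct a $j$-system $B^j$ for the probes $\sigma_0,\dots,\sigma_{j-1}$ and open sets $O(s)\subseteq G$ for $s\in2^j$, so that:
\begin{enumerate}[label=(\roman*)]
\item $L_{j-1}[B^j(s)]\cdot L_{j-1}[B^j(0^j)]^{-1}\subseteq O(s)$ for all $s\in 2^j$;
\item if $u\in2^{j+1}$ extends $s\in 2^j$, then $\overline{O(u)}\subseteq O(s)$ and $\overline{B^{j+1}_n(u)}\subseteq B^j_n(s)$ for $n<j$, and the sets $O(u)$ and $B^{j+1}_n(u)$ for $n\leq j$ have diameter at most $2^{-j}$;
\item if $s,t\in2^j$ and $s\equiv_{\nu(j)}t$, then $O(s0)O(t1)^{-1}$ is disjoint from $F_k$ for all $k\leq\nu(j)$.
\end{enumerate}
We start with no probes and with $O(\emptyset)=G$. At stage $j$, we are given $B^j$ and the sets $O(s)$ for $s\in2^j$. We modify a working copy $B$ of $B^j$ in three steps.

\smallskip
\emph{Step 1: adding a probe.} All elements of $2^j$ are $\equiv_j$-equivalent, so the new set $B_j(s)$ must be the same for all $s$.

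In case (b), let $\sigma_j=\rho$ and let $B_j(s)$ be its whole domain. In case (a), we arrange that
\begin{equation}
\label{eq:escape}
\tag{$\dagger_j$}
L_j\restr_{B(s)}\text{ escapes }F_j\text{ for every }s\in2^j.
\end{equation}
To do this, begin with $\sigma_j$ equal to $e$ on a one-point space, and go through the elements $s\in2^j$ in turn. Apply Lemma~\ref{lem:escape} to $F_j$ and $L_j\restr_{B(s)}$. This gives an open set $U$, which we may take to be a box, and a probe $\sigma'$ with some domain $P'$. Shrink the system so that $B(s)=U$. Then replace $\sigma_j$ by $\sigma_j\otimes\sigma'$, and the common set $B_j(s)$ by $B_j(s)\times P'$. Now $L_j\restr_{B(s)}$ escapes $F_j$. The sequences treated earlier keep this property, because their probes have only been restricted and multiplied on the right. After the last $s$ has been treated, $\sigma_j$ is never changed again.

In either case, take an array $x$ in the system. The points $x_j(s)$ all coincide, so (i) gives $L_j(x(s))L_j(x(0^j))^{-1}\in O(s)$. By shrinking the system around $x$, we ensure that
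\begin{equation}
\label{eq:control}
\tag{$\ddagger$}
L_j[B(s)]\cdot L_j[B(0^j)]^{-1}\subseteq O(s)\quad\text{for all }s\in 2^j.
\end{equation}

\smallskip
\emph{Step 2: splitting.} Let $n=\nu(j)$, so $n\leq j$. We find a $(j+1)$-array $y$ with $y(s0),y(s1)\in B(s)$ for all $s\in2^j$, such that
\begin{equation}
\label{eq:split}
\tag{$\S$}
L_n(y(s0))L_n(y(t1))^{-1}\notin F_k\quad\text{whenever }s\equiv_nt\text{ and }k\leq n.
\end{equation}

In case (a), start from the $(j+1)$-system given by $B'(s0)=B'(s1)=B(s)$, and go through the triples $(s,t,k)$ from \eqref{eq:split} in turn. The probe $L_n\restr_{B'(s0)}$ escapes $F_k$. Indeed, $k\leq n\leq j$, so it arises from one of the probes in $(\dagger_k)$ by restriction and multiplication on the right. Hence, for any $q\in B'(t1)$, there is $p\in B'(s0)$ with $L_n(p)L_n(q)^{-1}\notin F_k$. For $m\leq n$ we have $s0\not\equiv_mt1$, so the sets $B'_m(s0)$ and $B'_m(t1)$ can be shrunk independently, around $p_m$ and $q_m$. Since $F_k$ is closed, we can do this so that $L_n[B'(s0)]\cdot L_n[B'(t1)]^{-1}$ misses $F_k$. At the end, let $y$ be any array in $B'$.

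In case (b), fix an array $x$ in $B$. Consider a $\equiv_n$-class $Q\subseteq2^j$, and let $V$ be the common value of $B_n(s)$ for $s\in Q$. Apply Lemma~\ref{lem:thin} to $A=\rho[V]$ and the $\tau$-thin sets
\[
L_{n-1}(x(s))^{-1}\,F_k\,L_{n-1}(x(t)),\qquad s,t\in Q,\quad k\leq n.
\]
We get $p,q\in V$ such that $\rho(p)\rho(q)^{-1}$ lies in none of them. For $s\in Q$, put $y_n(s0)=p$ and $y_n(s1)=q$, and put $y_m(s0)=y_m(s1)=x_m(s)$ for $m\neq n$. Doing this for every class $Q$ yields a $(j+1)$-array satisfying \eqref{eq:split}.

\smallskip
\emph{Step 3: shrinking.} For $u\in2^{j+1}$, let $g(u)=L_j(y(u))L_j(y(0^{j+1}))^{-1}$. By \eqref{eq:control}, we have $g(u)\in O(u\restr_j)$. If $s\equiv_nt$, then $s0\equiv_mt1$ for all $m>n$, so
\[
g(s0)g(t1)^{-1}=L_n(y(s0))L_n(y(t1))^{-1}\notin F_0\cup\dots\cup F_n.
\]
Thus sufficiently small neighbourhoods $O(u)$ of the points $g(u)$ satisfy (iii) and their part of (ii). A sufficiently small $(j+1)$-system $B^{j+1}$ around $y$, with $B^{j+1}(u)\subseteq B(u\restr_j)$, then satisfies (i) and the rest of (ii). This completes stage $j$.

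\smallskip
\emph{The embedding.} For $z\in2^{\bN}$, let $f(z)$ be the unique point of $\bigcap_jO(z\restr_j)$, and let $x_n(z)$ be the unique point of $\bigcap_{j>n}B^j_n(z\restr_j)$. The map $f$ is continuous. It is injective, because $e\in F_0$, so that (iii) with $s=t$ gives $O(s0)\cap O(s1)=\emptyset$. By (i), we have $f(z)=\lim_jL_j(x(z))L_j(x(0^{\infty}))^{-1}$, and therefore
\[
f(z)f(z')^{-1}=\lim_jL_j(x(z))L_j(x(z'))^{-1}.
\]

If $z\equiv_nz'$, then $x_m(z)=x_m(z')$ for all $m\geq n$. The sequence on the right is then eventually constant, so $f(z)f(z')^{-1}\in H$.

Now suppose that $z$ and $z'$ are not $\Eone$-equivalent, so that $\nu$ is unbounded on $D=\{j\mid z(j)\neq z'(j)\}$. There are infinitely many $j\in D$ such that $\nu(j)>\nu(i)$ for all $i\in D$ below $j$. For these $j$ we have $z\restr_j\equiv_{\nu(j)}z'\restr_j$, and the values $\nu(j)$ tend to infinity. Exchanging $z$ and $z'$ if necessary, we may assume that infinitely many of them satisfy $z(j)=0$ and $z'(j)=1$. By (iii), $f(z)f(z')^{-1}$ lies in no $F_k$, and hence not in $H$.
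\end{proof}

We now use case (a) once and case (b) three times.

\begin{thm}
\label{thm:cover}
Suppose that $\Eone\not\sqsubseteq_cE_H$. Then there is a probe $\rho$ such that the closure of each piece of $\rho$ contains a set $Ch$, with $C$ thick and $h\in H$.

Consequently, whenever $H$ is covered by countably many closed sets, one of them contains such a set $Ch$.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:embed}(a), $H$ is not covered by countably many closed sets which are not weakly syndetic. By Lemma~\ref{lem:prune}, there is a probe $\rho_0$ all of whose pieces have weakly syndetic closures.

Suppose that $\rho_i$ has been defined. By Proposition~\ref{prop:embed}(b), applied to the probes $\rho_0$ and $\rho_i$, the group $H$ is not covered by countably many $\rho_i$-thin sets. By Lemma~\ref{lem:prune}, there is a probe $\rho_{i+1}$ such that no piece of $\rho_{i+1}$ has $\rho_i$-thin closure.

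Let $\cF_i$ be the family of closures of pieces of $\rho_i$, and write $F^{\Delta}=\overline{FF^{-1}}$. By the above, each member of $\cF_{i+1}$ contains $aF^{\Delta}b$ for some $F\in\cF_i$ and $a,b\in H$. Since $(aFb)^{\Delta}=aF^{\Delta}a^{-1}$, each member of $\cF_2$ contains $aF^{\Delta\Delta}b$ for some $F\in\cF_0$ and $a,b\in H$. For any $h\in F\cap H$, we have
\[
F^{\Delta\Delta}\supseteq\overline{FF^{-1}F}\cdot h^{-1}.
\]
So all members of $\cF_2$ are syndetic, by Proposition~\ref{prop:syndetic}. Finally, each member of $\cF_3$ contains a set $aF^{\Delta}b=(aF^{\Delta}a^{-1})ab$ with $F\in\cF_2$, and $aF^{\Delta}a^{-1}$ is thick by Proposition~\ref{prop:thick}. Thus $\rho=\rho_3$ is as required.

The last assertion follows from the Baire category theorem in the domain of $\rho$.
\end{proof}

\section{Polishability}
\label{sec:polish}

In this section, we prove the Main Theorem. Until the end of the proof of Theorem~\ref{thm:polishable}, $H$ is an analytic subgroup of a Polish group $G$, and we assume that $\Eone\not\sqsubseteq_cE_H$.

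\subsection{Preparatory lemmas on hulls}

\begin{dfn}
A \emph{hull} is a group $K$ with $H\leq K\leq G$, equipped with a Polish group topology which is finer than the one inherited from $G$ and in which $H$ is dense.\lz
\end{dfn}

If $K$ is a hull, then $H$ is analytic in $K$. A continuous embedding of $\Eone$ into the coset relation of $H$ in $K$ would also be one into $E_H$. So Theorem~\ref{thm:cover} applies with $K$ in place of $G$.

\begin{lem}
\label{lem:derived}
For every hull $K$ there is a hull $K'\leq K$, with continuous inclusion, such that the sets $C\cap H$, for $C$ thick in $K$, form a neighbourhood base at $e$ for the topology induced on $H$ by $K'$.
\end{lem}
\begin{proof}
We work in $K$, and take $\rho$ from Theorem~\ref{thm:cover}. If $S$ is a piece of $\rho$, then $\overline S$ is syndetic, so $\overline{SS^{-1}}$ is thick. Conversely, every thick set contains a set of this form, where $S$ is the image of a member of a fixed countable base. Hence the filter generated by the thick sets is countably generated.

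Let $C$ be thick. Using the probe $\rho\otimes\rho$, we find pieces $S,T$ of $\rho$ with $STT^{-1}S^{-1}\subseteq C$. We have $\overline S\supseteq C_1h$ for some thick $C_1$ and some $h\in H$, and in particular $h\in\overline S$. Since $C$ is closed,
\[
C\supseteq C_1\cdot h\overline{TT^{-1}}h^{-1}.
\]
So $C$ contains a product of two thick sets.

Together with Proposition~\ref{prop:thick}, this shows that the sets $C\cap H$ form a neighbourhood base at $e$ for a first countable group topology on $H$, finer than the one induced by $K$. Thick sets are syndetic, so countably many right translates of any of these neighbourhoods cover $H$. Hence the topology is separable.

Let $K'$ be the two-sided completion, and let $\iota\colon K'\to K$ be the continuous homomorphism extending the identity on $H$ (Fact~\ref{fct:completion}). It remains to check that $\iota$ is injective, for then we can identify $K'$ with its image. Suppose that $\iota(x)=e$, and take $h_i\in H$ with $h_i\to x$ in $K'$. Then $h_i\to e$ in $K$. If $C$ is thick, then $h_ih_j^{-1}\in C$ for all large $i,j$. Since $C$ is closed in $K$, letting $j\to\infty$ gives $h_i\in C$ for all large $i$. Thus $h_i\to e$ in $K'$, and $x=e$.
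\end{proof}

Define hulls $G_\alpha$ for $\alpha<\omega_1$ as follows. Let $G_0$ be the closure of $H$ in $G$, and let $G_{\alpha+1}=G_\alpha'$. For a limit ordinal $\delta$, let $G_\delta$ be the closure of the diagonal copy of $H$ in $\prod_{\alpha<\delta}G_\alpha$. This closure consists of constant sequences, so we may regard it as a subgroup of $G$.

Let $t_\alpha$ be the topology induced on $H$ by $G_\alpha$, and let $\cl_\alpha$ denote closure in $(H,t_\alpha)$. These are second countable group topologies, and they increase with $\alpha$. For limit $\delta$, the union $\bigcup_{\alpha<\delta}t_\alpha$ is a base of $t_\delta$. Lemma~\ref{lem:derived} and Theorem~\ref{thm:cover}, applied to $G_\alpha$, give the following.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The topology $t_{\alpha+1}$ has a neighbourhood base at each point consisting of $t_\alpha$-closed sets.
\item\label{H2} If $C$ is a $t_{\alpha+1}$-neighbourhood of $e$, then every $t_\alpha$-continuous probe has a piece $S$ with $SS^{-1}\subseteq C$.
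\item\label{H3} If $H$ is the union of countably many $t_\alpha$-closed sets, then one of them has nonempty $t_{\alpha+1}$-interior.
\end{enumerate}

\begin{dfn}
The \emph{negligible} subsets of $H$ form the $\sigma$-ideal generated by the sets $F\subseteq H$ which are closed in some $t_\alpha$ and satisfy $F\Gamma\neq H$ for every countable $\Gamma\subseteq H$.

For $A\subseteq H$, we denote by $[A]_\alpha$ the set of those $h\in H$ such that $A\cap O$ is non-negligible for every $t_\alpha$-neighbourhood $O$ of $h$.\lz
\end{dfn}

\begin{lem}
\label{lem:negligible}\leavevmode
\begin{enumerate}
\item\label{it:neg_proper} $H$ is not negligible.
\item\label{it:neg_int} A non-negligible $t_\alpha$-closed set has nonempty $t_{\alpha+1}$-interior.
\item\label{it:neg_kernel} The set $[A]_\alpha$ is $t_\alpha$-closed and contained in $\cl_\alpha A$, and $A\setminus[A]_\alpha$ is negligible.
\item\label{it:neg_coherent} If $\alpha\leq\beta$, then $[A]_\alpha=\cl_\alpha[A]_\beta$.
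\end{enumerate}
\end{lem}
\begin{proof}
For \eqref{it:neg_proper}, suppose that countably many generators of the ideal cover $H$. They are all closed in a single $t_\alpha$. By \ref{H3}, one of them has nonempty $t_{\alpha+1}$-interior. By second countability, countably many of its right translates cover $H$, a contradiction.

For \eqref{it:neg_int}, countably many right translates of the set cover $H$, so \ref{H3} applies.

Point \eqref{it:neg_kernel} follows from the definition and the second countability of $t_\alpha$.

In \eqref{it:neg_coherent}, the inclusion $\supseteq$ is clear. If $O\in t_\alpha$ meets $[A]_\alpha$, then $A\cap O$ is not negligible, so it meets $[A]_\beta$ by \eqref{it:neg_kernel}.
\end{proof}

\subsection{Preparatory lemmas on reflection}
Fix a surjection $\pi\colon\cN\to H$ which is continuous as a map into $G$. Let $t^*_\alpha$ be the topology on $\cN$ generated by the usual one and the sets $\pi^{-1}[O]$ for $O\in t_\alpha$. It is Polish, because it identifies $\cN$ with the graph of $\pi$, which is closed in $\cN\times G_\alpha$. Fix a countable base $\cB_\alpha$ of $t_\alpha^*$, and let $\cB=\bigcup_{\alpha<\omega_1}\cB_\alpha$.

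For a $\sigma$-ideal $\cI$ on $\cN$, possibly improper, let $\supp_\alpha\cI$ be the complement of the union of all $t_\alpha^*$-open members of $\cI$. This set is $t_\alpha^*$-closed, it decreases with $\alpha$, and its complement belongs to $\cI$.

Let $\kappa$ be a sufficiently large regular cardinal. Take a countable elementary submodel $M$ of the structure of all sets of hereditary cardinality less than $\kappa$, such that $M$ contains $G$, $H$, $\pi$ and the sequences $(G_\alpha)_{\alpha<\omega_1}$ and $(\cB_\alpha)_{\alpha<\omega_1}$. Put
\[
\lambda=M\cap\omega_1.
\]
Then $\lambda$ is a countable limit ordinal, and every countable element of $M$ is a subset of $M$. In particular, $\cB_{<\lambda}:=\bigcup_{\alpha<\lambda}\cB_\alpha$ is a base of $t_\lambda^*$ contained in $M$. We will also use the following consequence of elementarity.
\begin{enumerate}[label=(R)]
\item\label{R} A subset of $\omega_1$ which belongs to $M$ and contains all $\alpha<\lambda$ is the whole of $\omega_1$.
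\end{enumerate}
Indeed, the least element of its complement would belong to $M$.

Our aim is to show that $H=G_{\lambda+1}$. Although $t_{\lambda+1}$ is defined at a stage outside $M$, its neighbourhoods of $e$ are controlled by sequences in $M$.

\begin{lem}
\label{lem:coded}
Let $D$ be a $t_{\lambda+1}$-neighbourhood of $e$. Then $M$ contains a decreasing sequence $(C_\alpha)_{\alpha<\omega_1}$ such that each $C_\alpha$ is a $t_{\alpha+1}$-neighbourhood of $e$ and $\bigcap_{\alpha<\lambda}C_\alpha\subseteq D$.
\end{lem}
\begin{proof}
By \ref{H1}, we may assume that $D$ is $t_\lambda$-closed. Let $\cI$ be the $\sigma$-ideal of subsets of $\cN$ with negligible image under $\pi$, and let $P=\supp_\lambda\cI$. As $H$ is not negligible, $P$ is nonempty. So $\pi\restr_P$, with the topology $t_\lambda^*$ on $P$, is a $t_\lambda$-continuous probe. By \ref{H2}, there is $B\in\cB_{<\lambda}$ meeting $P$ such that $S=\pi[B\cap P]$ satisfies $SS^{-1}\subseteq D$.

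The set $A=\pi[B]$ belongs to $M$, and it is not negligible, since $B$ meets $P$. Put $C_\alpha=[A]_\alpha[A]_\alpha^{-1}$. This is a decreasing sequence which belongs to $M$. By Lemma~\ref{lem:negligible}\eqref{it:neg_int} and \eqref{it:neg_kernel}, the set $[A]_\alpha$ has nonempty $t_{\alpha+1}$-interior, so $C_\alpha$ is a $t_{\alpha+1}$-neighbourhood of $e$.

The set $A\setminus S$ is contained in $\pi[\cN\setminus P]$, so it is negligible. Hence $[A]_\lambda\subseteq\cl_\lambda S$, and so $C_\lambda\subseteq D$. By Lemma~\ref{lem:negligible}\eqref{it:neg_coherent}, for $\alpha<\lambda$ we get $C_\alpha\subseteq\cl_\alpha C_\lambda\subseteq\cl_\alpha D$. Finally, $\bigcap_{\alpha<\lambda}\cl_\alpha D=\cl_\lambda D=D$.
\end{proof}

\begin{lem}
\label{lem:reflection}
If $A\subseteq H$ belongs to $M$, then $[A]_{\lambda+1}=[A]_\lambda$.
\end{lem}
\begin{proof}
Let $h\in[A]_\lambda$ and let $D$ be a $t_{\lambda+1}$-neighbourhood of $e$. Since $[A]_{\lambda+1}$ is a $t_{\lambda+1}$-closed subset of $[A]_\lambda$, it is enough to show that it meets $Dh$. Take $(C_\alpha)_{\alpha<\omega_1}\in M$ from Lemma~\ref{lem:coded}.

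Call a set $B\in\cB$ \emph{narrow} over a $\sigma$-ideal $\cI$ if $B\notin\cI$ and for every $\alpha<\omega_1$ there is $\beta<\omega_1$ such that
\[
\pi[B\cap\supp_\beta\cI]\cdot\pi[B\cap\supp_\beta\cI]^{-1}\subseteq C_\alpha.
\]
By transfinite recursion, choose sets $B_i\in\cB$, for as long as possible, so that $B_i$ is narrow over the $\sigma$-ideal $\cI_i$ generated by $\{B_j\mid j<i\}$. The sets $B_i$ are distinct, so the recursion stops at some ordinal $\theta$, and then no set is narrow over $\cI_\theta$. By elementarity, we may assume that the sequence $(B_i)_{i<\theta}$ belongs to $M$.

We claim that $\cN\in\cI_\theta$. Otherwise, $P=\supp_\lambda\cI_\theta$ is nonempty. By \ref{H2}, there is $B\in\cB_{<\lambda}$ meeting $P$ such that $\pi[B\cap P]\cdot\pi[B\cap P]^{-1}\subseteq C_\lambda$. Then $B\notin\cI_\theta$. Moreover, for each $\alpha<\lambda$ there is $\beta$ as in the definition of narrowness, namely $\beta=\lambda$. As $B$, $\cI_\theta$ and $(C_\alpha)_\alpha$ belong to $M$, by \ref{R} there is such a $\beta$ for each $\alpha<\omega_1$. So $B$ is narrow over $\cI_\theta$, a contradiction.

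Thus $\cN$ is covered by countably many sets $B_i$, and by elementarity, by those with $i\in M$. Choose $x\in\cN$ with $\pi(x)=h$, and let $i$ be the least element of $M\cap\theta$ such that $x\in B_i$.

Then $x\in\supp_\lambda\cI_i$. For if not, $x$ lies in some $B\in\cB_{<\lambda}\cap\cI_i$. This $B$ is covered by countably many $B_j$ with $j<i$. Since $B,i\in M$, it is covered by those with $j\in M\cap i$, contradicting the choice of $i$.

Put $S_\alpha=\pi[B_i\cap\supp_\alpha\cI_i]$. This is a decreasing sequence which belongs to $M$, and $h\in S_\lambda$. For $\alpha<\lambda$, the ordinal $\beta$ given by the narrowness of $B_i$ can be found in $M$, hence below $\lambda$. Therefore
\[
S_\lambda S_\lambda^{-1}\subseteq\bigcap_{\alpha<\lambda}C_\alpha\subseteq D,
\]
and so $S_\lambda\subseteq Dh$. For every $\alpha<\lambda$, the set $S_\alpha\cap[A]_\alpha$ is nonempty, as it contains $h$. By \ref{R}, it is nonempty for every $\alpha<\omega_1$. In particular, $[A]_{\lambda+1}$ meets $S_{\lambda+1}$, which is contained in $Dh$.
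\end{proof}

\subsection{Results on Polishability}

\begin{thm}
\label{thm:polishable}
We have $H=G_{\lambda+1}$. In particular, $H$ is Polishable.
\end{thm}
\begin{proof}
Write $K=G_{\lambda+1}$ and fix a complete metric on $K$. By Fact~\ref{fct:pettis}, it suffices to show that $H$ is not meagre in $K$. So let $Z_k$, for $k\in\bN$, be closed and nowhere dense in $K$. We will find an element of $H$ outside all of them.

For $s\in\bN^{<\bN}$, let $H_s$ be the image under $\pi$ of the set of all extensions of $s$. These sets belong to $M$. We construct sequences $s_k\in\bN^k$, each extending the previous one, and nonempty open sets $O_k\subseteq K$, such that
\[
O_k\cap H\subseteq[H_{s_k}]_\lambda,\qquad\overline{O_{k+1}}\subseteq O_k\setminus Z_k,\qquad\operatorname{diam}O_{k+1}\leq2^{-k}.
\]
A suitable $O_0$ exists by Lemma~\ref{lem:negligible}.

Given $s_k$ and $O_k$, choose a nonempty open $O\subseteq K$ of diameter at most $2^{-k}$ with $\overline O\subseteq O_k\setminus Z_k$. Take $h\in O\cap H$ and, using \ref{H1}, a $t_\lambda$-closed $t_{\lambda+1}$-neighbourhood $D\subseteq O\cap H$ of $h$. By Lemma~\ref{lem:reflection}, we have $h\in[H_{s_k}]_{\lambda+1}$, so $D\cap H_{s_k}$ is not negligible. Hence $D\cap H_{s_{k+1}}$ is not negligible for some immediate extension $s_{k+1}$ of $s_k$. By Lemma~\ref{lem:negligible}\eqref{it:neg_kernel}, the $t_\lambda$-closed set $D\cap[H_{s_{k+1}}]_\lambda$ is not negligible either. By Lemma~\ref{lem:negligible}\eqref{it:neg_int}, it contains $O_{k+1}\cap H$ for some nonempty open $O_{k+1}\subseteq O$.

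Let $g$ be the unique point of $\bigcap_kO_k$, and let $x=\bigcup_ks_k\in\cN$. Then $g$ lies in no $Z_k$. Choose $h_k\in O_k\cap H$. These points converge to $g$ in $K$, and hence in $G$. On the other hand, $h_k$ lies in the closure of $H_{s_k}$ in $G$, so the continuity of $\pi$ gives $h_k\to\pi(x)$ in $G$. Thus $g=\pi(x)\in H$.
\end{proof}

We can now state the Main Theorem in full.

\begin{cor}
\label{cor:main}
Let $H$ be an analytic subgroup of a Polish group $G$. The following are equivalent:
\begin{enumerate}
\item\label{it:m1} $H$ is Polishable,
\item\label{it:m2} $E_H$ is the orbit equivalence relation of a free continuous action of a Polish group on $G$,
\item\label{it:m3} $E_H$ is Borel reducible to the orbit equivalence relation of a Borel action of a Polish group,
\item\label{it:m4} $\Eone\not\leq_BE_H$,
\item\label{it:m5} $\Eone\not\sqsubseteq_cE_H$.
\end{enumerate}
In particular, if $H$ is not Borel, then $\Eone\sqsubseteq_cE_H$.
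\end{cor}
\begin{proof}
To get \eqref{it:m2} from \eqref{it:m1}, let $H$, with its Polish topology, act by left translations. The implications \eqref{it:m2}$\Rightarrow$\eqref{it:m3} and \eqref{it:m4}$\Rightarrow$\eqref{it:m5} are trivial, \eqref{it:m3}$\Rightarrow$\eqref{it:m4} is Fact~\ref{fct:KL}, and \eqref{it:m5}$\Rightarrow$\eqref{it:m1} is Theorem~\ref{thm:polishable}.
\end{proof}

\begin{rem}
\label{rem:definability}
Some definability assumption is needed. The kernel of a $\mathbf Q$-linear surjection $\mathbf R\to\mathbf Q$ has countably many cosets, so $\Eone$ does not reduce to its coset relation. It is a dense, non-meagre, proper subgroup, so by Fact~\ref{fct:pettis} it is not Polishable.\lz
\end{rem}

\section{Invariant equivalence relations}
\label{sec:inv}

\subsection{Results for Polish group actions}
On a single orbit, an invariant equivalence relation is determined by the stabiliser of one class. In \cite{Rz18}, this is how Fact~\ref{fct:miller} is brought to bear on invariant relations. Corollary~\ref{cor:main} can be used in the same way.

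\begin{cor}
\label{cor:invariant}
Let a Polish group $G$ act continuously on a Polish space $X$, and let $E$ be an analytic $G$-invariant equivalence relation on $X$. For every $x\in X$, exactly one of the following holds:
\begin{enumerate}
\item the setwise stabiliser of $[x]_E$ is Polishable,
\item $\Eone\leq_BE\restr_{G\cdot x}$.
\end{enumerate}
In the first case, $E\restr_{G\cdot x}$ is Borel, and it is Borel bireducible with the orbit equivalence relation of a free continuous action of a Polish group.
\end{cor}
\begin{proof}
The stabiliser is $H=\{g\in G\mid gx\mathrel Ex\}$, so it is analytic. By invariance, the map $\Psi(g)=g^{-1}x$ is a reduction of $E_H$ onto $E\restr_{G\cdot x}$. Its fibres are the right cosets of the stabiliser of $x$, which is closed, so they have a Borel transversal \cite[12.17]{Kec95}. By the Lusin--Souslin theorem, $G\cdot x$ is Borel and $\Psi$ has a Borel section. Hence $E\restr_{G\cdot x}\sim_BE_H$, and we apply Corollary~\ref{cor:main}.
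\end{proof}

\subsection{Results for strong types}
Let $T$ be a countable complete theory. Let $E$ be a bounded invariant equivalence relation on the set of realisations of a complete type over $\emptyset$ in countably many variables. As usual, descriptive set-theoretic properties of $E$ refer to the relation it induces on the Polish space of types over a countable model; see \cite[Section 2]{KR20}.

\begin{fct}[{\cite[Main Theorem and Theorem 3.2]{KR20}}]
\label{fct:KR}
Assume that $E$ is analytic, and that $T$ has NIP or $E$ is coarser than the Kim--Pillay equivalence. Then $E\sim_BE_H$ for some analytic subgroup $H$ of a compact Polish group.\lz
\end{fct}

\begin{cor}
Under the hypotheses of Fact~\ref{fct:KR}, exactly one of the following holds:
\begin{enumerate}
\item $E$ is Borel, and $E\sim_BE_H$ for a Polishable subgroup $H$ of a compact Polish group,
\item $\Eone\leq_BE$.
\end{enumerate}
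\end{cor}
\begin{proof}
Combine Fact~\ref{fct:KR} with Corollary~\ref{cor:main}.
\end{proof}

\section{Further problems}

\subsection{Coanalytic subgroups}
Analyticity enters the proof twice: in Lemma~\ref{lem:prune}, and through the map $\pi$ in Section~\ref{sec:polish}. The second use seems hard to replace by any regularity property of $H$, while the group in Remark~\ref{rem:definability} does not even have the Baire property.

\begin{qu}
Does ZFC prove that some Polish group has a coanalytic subgroup $H$ which is not Polishable, although $\Eone\not\leq_BE_H$?\lz
\end{qu}

\subsection{The length of the approximation}
The ordinal $\lambda$ in Theorem~\ref{thm:polishable} comes from an elementary submodel, which is probably much more than is needed.

\begin{qu}
Suppose that $G$ is recursively presented and that $H$ is a Polishable subgroup which is lightface $\Sigma^1_1$. Is $H=G_{\omega_1^{\mathrm{CK}}+1}$?\lz
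\end{qu}

\subsection{Non-transitive actions}
Corollary~\ref{cor:invariant} treats one orbit at a time. For closedness, \cite{Rz18} shows that weak orbitality with a closed witness is enough to put the orbits together.

\begin{qu}
Let a compact Polish group act continuously on a Polish space, and let $E$ be an analytic invariant equivalence relation which is weakly orbital by closed, in the sense of \cite{Rz18}. If the stabiliser of every $E$-class is Polishable, is $E$ Borel reducible to an orbit equivalence relation?\lz
\end{qu}

\begin{thebibliography}{Sol99b}

\bibitem[AT08]{AT08}
A.~Arhangel'skii and M.~Tkachenko, \emph{Topological groups and related structures}, Atlantis Press, 2008.

\bibitem[FS06]{FS06}
I.~Farah and S.~Solecki, \emph{Borel subgroups of Polish groups}, Adv. Math. \textbf{199} (2006), 499--541.

\bibitem[Gao09]{Gao09}
S.~Gao, \emph{Invariant descriptive set theory}, CRC Press, 2009.

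\bibitem[Kec95]{Kec95}
A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem[KL97]{KL97}
A.~S. Kechris and A.~Louveau, \emph{The classification of hypersmooth Borel equivalence relations}, J. Amer. Math. Soc. \textbf{10} (1997), 215--242.

\bibitem[KR20]{KR20}
K.~Krupi\'nski and T.~Rzepecki, \emph{Galois groups as quotients of Polish groups}, J. Math. Log. \textbf{20} (2020); arXiv:1804.09247.

\bibitem[Lup26]{Lup26}
M.~Lupini, \emph{Complexity classes of Polish subgroups}, arXiv:2202.01965, version of November 2026.

\bibitem[Mil77]{Mil77}
D.~E. Miller, \emph{On the measurability of orbits in Borel actions}, Proc. Amer. Math. Soc. \textbf{63} (1977), 165--170.

\bibitem[Nad74]{Nad74}
M.~Nadel, \emph{Scott sentences and admissible sets}, Ann. Math. Logic \textbf{7} (1974), 267--294.

\bibitem[Rz18]{Rz18}
T.~Rzepecki, \emph{Equivalence relations invariant under group actions}, J. Symb. Log. \textbf{83} (2018), 683--702.

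\bibitem[SR76]{SR76}
J.~Saint-Raymond, \emph{Espaces \`a mod\`ele s\'eparable}, Ann. Inst. Fourier \textbf{26} (1976), 211--256.

\bibitem[Sol94]{Sol94}
S.~Solecki, \emph{Covering analytic sets by families of closed sets}, J. Symbolic Logic \textbf{59} (1994), 1022--1031.

\bibitem[Sol99a]{Sol99a}
S.~Solecki, \emph{Analytic ideals and their applications}, Ann. Pure Appl. Logic \textbf{99} (1999), 51--72.

\bibitem[Sol99b]{Sol99b}
S.~Solecki, \emph{Polish group topologies}, in: Sets and Proofs, London Math. Soc. Lecture Note Ser. 258, Cambridge University Press, 1999, 339--364.

\bibitem[Sol09]{Sol09}
S.~Solecki, \emph{The coset equivalence relation and topologies on subgroups}, Amer. J. Math. \textbf{131} (2009), 571--605.

\end{thebibliography}

\end{document}
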